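\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}\newcommand{\BB}{\mathcal B}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\bL}{\mathbf L}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fM}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
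\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\St}{\mathrm{St}}\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Per}{\mathrm{Per}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\def\sm#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right)}
\def\ms#1{\langle #1\rangle}

\title[The refined exceptional zero conjecture]
{The refined exceptional zero conjecture\\ of Mazur and Tate at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur and Tate conjectured a congruence between the modular symbols of an
elliptic curve and its Tate periods at a set of split multiplicative primes.
We prove its $\ell$-part, with the valuations of the periods cleared from the
denominator, for every elliptic curve over $\Q$ and every odd prime~$\ell$,
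unless one of the Tate subgroups $\mu_\ell$ is rational. In that case the
congruence can fail. We also prove it for modular elliptic curves over totally
real fields, whenever the mod~$\ell$ Galois image is not solvable. The proof
expresses the congruence as the vanishing of a Pontryagin product in the
homology of a group of Hecke operators.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, with newform $f$ and
N\'eron lattice~$\Lambda$. Its modular symbols are the numbers
\[ \ms{x}=2\pi i\int_{i\infty}^x f(z)\,dz\in\Lambda\otimes\Q,\qquad x\in\Q. \]
Suppose that $E$ has split multiplicative reduction at $p$, with Tate period
$q=p^{\ord(q)}\tilde q$. The $p$-adic $L$-function of $E$ then has an
exceptional zero. Its derivative is $\log_p(q)/\ord(q)$ times the algebraic
part of $L(E,1)$, as conjectured in~\cite{MTT} and proved by Greenberg and
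Stevens~\cite{GS}. Mazur and Tate~\cite{MT} predicted that the formula holds
before taking logarithms: once denominators are cleared,
\begin{equation}\label{e0}
\ord(q)\sum_{a\in(\Z/p^n\Z)^\times}\ms{a/p^n}\otimes a=\ms{0}\otimes\tilde q
\qquad\text{in }\Lambda\otimes(\Z/p^n\Z)^\times/\{\pm1\}.
\end{equation}
They also conjectured a version for several primes $p$ at once. For a prime
$\ell$ dividing $p-1$, the $\ell$-part of~\eqref{e0} concerns the class of
$\tilde q$ modulo $p$, which the $p$-adic logarithm does not detect.

De Shalit~\cite{dS} proved this $\ell$-part for curves of prime conductor, when
$\ell\ge5$ does not divide the modular degree. His analogous theorem for
$J_0(p)$ was extended to Eisenstein primes by Lecouturier~\cite{Le}. For general
conductor and several primes~$p$, Bullach and Honnor~\cite{BH} used Kato's Euler
system to prove the $\ell$-part for $\ell\ge5$, assuming that the mod~$\ell$
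representation is surjective and that some local conditions hold. Here we treat
all odd $\ell$, with no local condition at $\ell$, and we allow $E[\ell]$ to be
reducible. No Euler system is used, and the argument works over totally real
fields too.

The idea is easiest to see for~\eqref{e0}. Put
$W=\Q_p^\times/(1+p^n\Z_p)=p^{\Z}\times\Delta$. Both~$q$ and
$\ms0\otimes p+\sum\ms{a/p^n}\otimes a$ are classes in $H_1(W)$, the second with
coefficients in $\Lambda$, and~\eqref{e0} asks that their product in
$H_2(W)\simeq\Delta$ vanish. Now $W$ acts on the homology $L$ of a modular curve
of level divisible by $p^n$, through $U_p$ and the diamond operators. We lift
the second class to $H_1(W,L)$, and we use the local Galois action to lift $q$ to
$H_1(W,\End L)$. The product of the lifts lies in $H_2(W,L)$. This group is
zero apart from an Eisenstein contribution, because $L$ is nearly free over the
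group ring of~$\Delta$.

To state the general result, put for $m\ge1$
\begin{equation}\label{e1}
\theta_m=\sum_{a\in(\Z/m\Z)^\times}\ms{a/m}\otimes[a]
\in\Lambda\otimes\Q[(\Z/m\Z)^\times].
\end{equation}
Let $S$ be a nonempty set of prime factors of $m$ at which $E$ has split
multiplicative reduction, let $q_p$ be the Tate period at $p\in S$, and let $m'$
be the part of $m$ prime to~$S$. If $p^n\|m$ and $t=p^eu$ with
$u\in\Z_p^\times$, we let $[t]\in(\Z/m\Z)^\times$ be the class which is $u$
modulo $p^n$ and $p^{-e}$ modulo $m/p^n$. In $\Z_\ell[(\Z/m\Z)^\times]$ consider
the ideals
\begin{equation}\label{e2}
I_p=\big([t]-1: t\in\Q_p^\times\big),\qquad I_S=\prod_{p\in S}I_p,\qquad
I=\sum_{p\in S}I_p .
\end{equation}
The quotient by $I$ is a quotient of $\Z_\ell[(\Z/m'\Z)^\times]$, so the latter
ring acts on $I_S/II_S$. We write $\Lambda_\ell=\Lambda\otimes\Z_\ell$.

\begin{thm}\label{T1}
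Let $\ell$ be an odd prime, and let $D\in\Q^\times$ be such that
$D\ms{x}\in\Lambda_\ell$ for all $x\in\Q$. Assume that
\begin{equation}\label{H}
\text{for each $p\in S$, the subgroup
$\mu_\ell\subset\overline{\Q}{}_p^{\times}/q_p^{\Z}$ of $E[\ell]$
is not defined over $\Q$.}
\end{equation}
Then $D\theta_m\in\Lambda_\ell\otimes I_S$, and
\[
\prod_{p\in S}\ord_p(q_p)\cdot D\theta_m\equiv
\prod_{p\in S}\big([q_p]-1\big)\cdot D\theta_{m'}
\pmod{\Lambda_\ell\otimes II_S}.
\]
\end{thm}

When $m'=1$, the ideal $I$ is the augmentation ideal and $\theta_1=\ms0$, so
this is the congruence of Mazur and Tate modulo $I^{|S|+1}$. For $m=p^n$ it is
the $\ell$-part of~\eqref{e0}. Condition~\eqref{H} holds if $E[\ell]$ is
irreducible. In that case we may take $D=1$ unless $\ell$ divides the Manin
constant, which requires $\ell^2\mid N$~\cite{Ma}. Since the Tate curve
$E/\mu_\ell$ has period $q_p^\ell$, the condition at $p$ also holds, for all
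$\ell$ at once, if $\ord_p(q_p)$ is maximal in the isogeny class of~$E$.
Example~\ref{ex2} shows that~\eqref{H} cannot be omitted.

Now let $F$ be a totally real field and $\fm$ a nonzero ideal of its ring of
integers. A $\Z_\ell$-valued modular symbol of a modular elliptic curve $E/F$
gives an element $\theta_\fm$ of $\Z_\ell[\Cl_\fm]$, where $\Cl_\fm$ is the narrow
ray class group (see \S\ref{s2.1}). Let $S$ be a nonempty set of split
multiplicative primes $v\mid\fm$. We define $\fm'$ and the ideals~\eqref{e2} as
before, with $[t]$ the class of $t\in F_v^\times$ in $\Cl_\fm$.

\begin{thm}\label{T2}
Let $E$ be a modular elliptic curve over a totally real field $F$, and let
$\ell$ be a prime such that the image of Galois on $E[\ell]$ is not solvable.
Then $\theta_\fm\in I_S$, and
\[
\prod_{v\in S}\ord_v(q_v)\cdot\theta_\fm\equiv
\prod_{v\in S}\big([q_v]-1\big)\cdot\theta_{\fm'}\pmod{II_S}.
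\]
\end{thm}

The hypothesis forces $\ell\ge5$, and by Serre's theorem~\cite{Se} it holds for
all but finitely many $\ell$. The prime $\ell$ may ramify in $F$ and may divide
the conductor of~$E$. Over totally real fields, the $p$-adic exceptional zero
formula is due to Mok~\cite{Mo} and Spie\ss~\cite{Sp}, and the lower bound for the order of
vanishing of $\theta_\fm$ to Bergunde and Gehrmann~\cite{BG1}. To our knowledge,
the congruence was not previously known for $F\ne\Q$.

We deduce both theorems in Section~\ref{S3} from a statement about automorphic
periods. Such periods were introduced by Darmon~\cite{Da}, and over general
fields in~\cite{Sp,BG2}. Write $S=\{v_1,\dots,v_r\}$. In Section~\ref{S2} we
attach an element $\Per_y(\lambda_1,\dots,\lambda_r)$ to an $S$-arithmetic
homology class $y$ and to locally constant homomorphisms $\lambda_i$ from
$F_{v_i}^\times$ to finitely generated $\Z_\ell$-modules $B_i$. The leading term
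of $\theta_\fm$ is a period of this kind, for formal reasons. The arithmetic
content is the following comparison, in which the $B_i$ may have torsion.

\begin{thm}\label{T3}
Under the hypotheses of Theorem~\ref{T1} or of Theorem~\ref{T2}, we have for all
$y$ and all $\lambda_1,\dots,\lambda_r$
\[
\prod_{i}\ord_{v_i}(q_{v_i})\cdot\Per_y(\lambda_1,\dots,\lambda_r)=
\Per_y(\ord_{v_1},\dots,\ord_{v_r})\otimes\bigotimes_i\lambda_i(q_{v_i}).
\]
\end{thm}

The proof occupies Section~\ref{S4}. Comparing the two periods by deforming the
Galois representation goes back to~\cite{GS}. The use of diamond operators as a
tame replacement for the weight is de Shalit's~\cite{dS}, and the use of deformed
principal series is that of Gehrmann and Rosso~\cite{GR}. These arguments deform
an eigenclass or rely on the structure of the Hecke algebra, and modulo $\ell$
congruences between eigenforms get in the way. Our Proposition~\ref{P4} works
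with the whole homology module, and needs no information on its structure over
the Hecke algebra.

Two parts of the conjectures of~\cite{MT} remain outside our results. We prove
nothing at $\ell=2$. Also, the formula can be stated with $\prod\ord_v(q_v)$ in the
denominator of the right side. That version is equivalent to ours if $\ell$
does not divide this product. Otherwise it can be stronger, and we do not prove it.

\section{Modular symbols and automorphic periods}\label{S2}

We define the elements $\theta_\fm$ in \S\ref{s2.1}, and extend the modular
symbol to the Steinberg representation in \S\ref{s2.2}. In \S\ref{s2.3} we
describe the universal principal series, which we use in \S\ref{s2.4} to express
the periods in terms of the homology of an abelian group.

\subsection{Mazur--Tate elements}\label{s2.1}
Let $F$ be totally real of degree $d$, with ring of integers $\OO$ and finite
adeles $\A$, and let $\ell$ be odd. Put $G=\PGL_2$, and identify $t\in\GL_1$ with
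$\sm t001\in G$. Let $F_+^\times$ and $G(F)^+$ be the subgroups of totally
positive elements, respectively of elements with totally positive determinant.
For an open subgroup $K\subset G(\widehat\OO)$ we have the Hilbert modular variety
\[ Y_K=G(F)^+\backslash\big(\mathcal H^d\times G(\A)/K\big). \]
Let $\DD$ be the group of degree zero divisors on $\PP^1(F)$. The Borel--Serre
compactification~\cite{BS} identifies Borel--Moore homology with group homology:
\begin{equation}\label{BM}
H^{\mathrm{BM}}_{i+1}(Y_K,\Z_\ell)\simeq
H_i\big(G(F)^+,\DD\otimes\Z_\ell[G(\A)/K]\big).
\end{equation}
This holds if the stabilizers of points have order prime to $\ell$, and it always
holds after tensoring with $\Q$.

Let $E/F$ be modular of conductor $\fn$. A \emph{modular symbol} of $E$ is a
linear map
\[ h:H_{d-1}\big(G(F)^+,\DD\otimes\Z_\ell[G(\A)/K_0(\fn)]\big)\to\cT \]
to a free $\Z_\ell$-module of finite rank, with $h\circ T_w=a_w(E)h$ for almost
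all primes~$w$. We treat two cases together:
\begin{itemize}
\item[(A)] the setting of Theorem~\ref{T1}, with $F=\Q$, $\cT=\Lambda_\ell$, and
$h\big((x)-(\infty)\big)=D\ms x$;
\item[(B)] the setting of Theorem~\ref{T2}, with $\cT=\Z_\ell$ and $h\ne0$.
\end{itemize}

Let $\cF=\A^\times/\widehat\OO^\times$ be the group of fractional ideals. By
Shapiro's lemma, $H_{d-1}(F_+^\times,\Z[\cF])$ is a sum of copies of
$H_{d-1}(\OO_+^\times,\Z)\simeq\Z$, one for each narrow ideal class. Fix a
generator of $H_{d-1}(\OO_+^\times,\Z)$ and let $\vartheta$ be the sum of its
copies. The class $\vartheta$ is invariant under $\cF$. If $M$ is an
$\A^\times$-module and $\phi\in M$ is fixed by $\widehat\OO^\times$, we let
\[ Z(\phi)\in H_{d-1}(F_+^\times,M) \]
be the image of $\vartheta$ under $x\mapsto x\phi$. If $M$ is a $G(F)^+$-module,
tensoring with $(0)-(\infty)$ and corestricting gives a map
\begin{equation}\label{cor}
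H_i(F_+^\times,M)\to H_i(G(F)^+,\DD\otimes M).
\end{equation}

Let $R=\Z_\ell[\Cl_\fm]$, on which $x\in\A^\times$ acts as multiplication by its
class $[x]$. Let $\varpi_v$ be a uniformizer at $v$. Define
$\phi=\bigotimes\phi_v\in\Z_\ell[G(\A)/K_0(\fn)]\otimes R$ by
\[
\phi_v=\sum_{a\in(\OO_v/v^{n})^\times}\sm{\varpi_v^n}a01\otimes[a]
\quad\text{if $v^n\|\fm$ with $n\ge1$},\qquad
\phi_v=1\otimes 1\quad\text{if }v\nmid\fm .
\]
It is fixed by $\widehat\OO^\times$. We let $\theta_\fm\in\cT\otimes R$ be the
image of $Z(\phi)$ under~\eqref{cor} followed by~$h$. This is the usual sum of
integrals over translated torus orbits, and its values at characters are
twisted central $L$-values, up to a period and local factors; see~\cite{BG1}.
In case~(A) it equals $\sum D\ms{-a/m}\otimes[a]$, which is $D[-1]$ times the
element~\eqref{e1}. The factor $[-1]$ occurs on both sides of Theorem~\ref{T1},
so we may use the present definition.

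\subsection{Homology with smooth coefficients}\label{s2.2}
Choose a rational prime $p_0\equiv-1\pmod\ell$ which splits completely in $F$ and
is prime to $\fm\fn$. It exists by Chebotarev's theorem, since $F$ is totally
real. The Iwahori subgroups of $\GL_2$ at the primes above $p_0$ have pro-order
prime to $\ell$. Let $K^S$ be the component of $K_0(p_0\fn)$ away from $S$, and
put $G_S=\prod_{v\in S}G(F_v)$. For a smooth $\Z_\ell[G_S]$-module $M$ we set
\[
\HH_j(M)=H_{d-1+j}\big(G(F)^+,\DD\otimes M\otimes\Z_\ell[G(\A^S)/K^S]\big)
\]
in case (A). In case (B) we use the same notation for the localization of this
group at the maximal ideal $\fM=(\ell,T_w-a_w(E))$ of
$\Z_\ell[T_w:w\nmid \ell p_0\fn]$.

We need the following theorem of Caraiani and Tamiozzo~\cite[Thm.~B]{CT}. For a
Hilbert modular variety attached to $\GL_2/F$, of any neat level, and a maximal
ideal of odd residue characteristic $\ell$ whose Galois representation has
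non-solvable image, the localizations of $H^i_c(\,\cdot\,,\FF_\ell)$ and
$H^i(\,\cdot\,,\FF_\ell)$ coincide, and they vanish for $i\ne d$.

\begin{lemma}\label{L1}
\emph{(i)} Let $M=\Z_\ell[G_S/K_S]$, with $K_S$ open in $\prod_{v\in S} G(\OO_v)$.
Then $\HH_0(M)$ is free of finite rank over $\Z_\ell$. In case \emph{(B)} we have
$\HH_j(M)=0$ for $j\neq0$.

\emph{(ii)} For every smooth $M$ we have $\HH_j(M)=0$ for $j<0$. In particular
$\HH_0$ is right exact.
\end{lemma}

\begin{proof}
(i) By the choice of $p_0$, the isomorphism~\eqref{BM} applies to $K=K_SK^S$. In
case~(A), $\HH_0(M)$ is the first homology of a compact curve relative to its
cusps, so it is free. In case (B), let $\widetilde K$ be the preimage of $K$ in
$\GL_2(\widehat\OO)$, and shrink it at $p_0$ until it is neat. Each component of
the resulting variety for $\GL_2$ covers a component of $Y_K$, and the degree
is prime to $\ell$: shrinking at $p_0$ contributes a factor prime to $\ell$, and
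passing from $\GL_2$ to $\PGL_2$ a power of $2$. So pullback is injective on
$H^i_c(Y_K,\FF_\ell)$. Therefore $H^i_c(Y_K,\FF_\ell)_\fM=0$ for $i\ne d$, and
the claims follow by universal coefficients.

(ii) Resolve $M$ by direct sums of modules as in (i).
\end{proof}

We write $C$ and $C_c$ for locally constant, respectively locally constant and
compactly supported functions, with values in $\Z_\ell$ unless otherwise stated.
Let $\St_v=C(\PP^1(F_v))/\Z_\ell$ and $\St=\bigotimes_{v\in S}\St_v$. As a module
over $F_v^\times$, we identify $\St_v$ with $C_c(F_v)$. The function
$\one_{\OO_v}$ is fixed by the Iwahori subgroup $K_0(v)$ and generates $\St_v$.
This gives a surjection
\begin{equation}\label{surj}
\Z_\ell\Big[G_S\big/\prod_{v\in S}K_0(v)\Big]\to\St .
\end{equation}

\begin{lemma}\label{L2}
The pullback of $h$ to level $K_0(p_0\fn)$ factors through a unique map
$\kappa:\HH_0(\St)\to\cT$.
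\end{lemma}

\begin{proof}
By strong multiplicity one, the coordinates of $h$ in $H^d_c(Y_{K_0(\fn)},\Q_\ell)$
are new vectors in copies of the automorphic representation of $E$. Its
components at $v\in S$ are the Steinberg representations. So if $\xi$ is in the
kernel of~\eqref{surj} and is fixed by~$K_S$, the composite of $h$ with the map
that $\xi$ induces on $\HH_0(\Z_\ell[G_S/K_S])$ vanishes after tensoring with $\Q$.
It vanishes because $\cT$ is torsion-free, and we conclude by right exactness.
\end{proof}

For a $\Z_\ell$-module $B$ we have $\HH_0(\St\otimes B)=\HH_0(\St)\otimes B$, and
we write $\kappa$ also for the induced map to $\cT\otimes B$.

\subsection{The universal principal series}\label{s2.3}
Fix $v\in S$ and write $\varpi=\varpi_v$. Let $\XX$ be the set of pairs
$(x,\delta)\in(F_v^2\smallsetminus0)\times F_v^\times$ modulo
$(x,\delta)\sim(sx,s^2\delta)$. The group $G(F_v)$ acts by
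$g(x,\delta)=(gx,\delta\det g)$. Scaling $\delta$ commutes with this action and
makes $\XX$ an $F_v^\times$-torsor over $\PP^1(F_v)$. It has the continuous section
\[
\sigma(x)=\big((x,1),1\big)\quad\text{for }x\in\OO_v,\qquad
\sigma(x)=\big((1,1/x),1\big)\quad\text{for }x\notin\OO_v .
\]

Let $V\subset\OO_v^\times$ be a subgroup of $\ell$-power index which contains
$1+\varpi^n\OO_v$ for some $n\ge1$. We put
\[
\Delta_v=\OO_v^\times/V,\qquad W_v=F_v^\times/V=\varpi^\Z\times\Delta_v,\qquad
P_v=C_c(\XX/V).
\]
The section $\sigma$ shows that $P_v$ is free over $\Z_\ell[W_v]$. Summation over
the fibres identifies its $W_v$-coinvariants with $C(\PP^1(F_v))$.

Let $J_v^0=K_0(v^n)\subset G(\OO_v)$, and let $J_v$ be the kernel of the
surjection $J_v^0\to\Delta_v$ given by the ratio of the diagonal entries. On
$\Z_\ell[G(F_v)/J_v]$ we have the right translations by $\Delta_v$, and the operator
\[ U_v:\ gJ_v\mapsto\sum_{b\in\OO_v/\varpi}g\sm{\varpi}b01J_v . \]
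The next lemma is a smooth form of the resolution of principal series in~\cite{KS}.

\begin{lemma}\label{L3}
Let $\Omega$ be the image of $\sigma(\OO_v)$ in $\XX/V$. The map
$\iota:gJ_v\mapsto\one_{g\Omega}$ induces an isomorphism
\[ \Z_\ell[G(F_v)/J_v][U_v^{-1}]\simeq P_v . \]
It commutes with $\Delta_v$, and it takes $U_v$ to the action of $\varpi\in W_v$.
\end{lemma}

\begin{proof}
The set $\Omega$ is the $J_v$-orbit of $\xi=\sigma(0)$. We have
$\sm ab01\big((x,1),1\big)=\big((ax+b,1),a\big)$, which gives the last two
assertions. It also shows that the image contains all functions supported above
$\OO_v$. The complement of $\OO_v$ in $\PP^1(F_v)$ is a translate of $\OO_v$, so
the map is surjective.

Let $N^-$ be the lower unipotent subgroup, and put
$N_j=\varpi^j(N^-\cap J_v)\varpi^{-j}$. These subgroups increase to $N^-$. The
stabilizer of $\xi$ is $N^-V$. From this and the Iwahori factorization of $J_v$
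we get, for a finitely supported function $\varphi$ on $G(F_v)/J_v$,
\[
\iota(\varphi)(g\xi)=\sum_{u\in N^-/N_0}\varphi(gu),\qquad
(U_v^j\varphi)(g\varpi^j)=\sum_{u\in N_j/N_0}\varphi(gu).
\]
Let $\Sigma\subset G(F_v)$ be the support of $\varphi$, and take $j$ so large that
$N^-\cap\Sigma^{-1}\Sigma\subset N_j$. If the second sum has a nonzero term, then it
contains all the nonzero terms of the first. Thus $\iota(\varphi)=0$ implies
$U_v^j\varphi=0$.
\end{proof}

We choose $V$ for each $v\in S$, write $\Delta$, $W$, $J$, $J^0$ for the
products over $S$, and put $P=\bigotimes P_v$. So $W\simeq\Z^r\times\Delta$.
Composing $\kappa$ with the map induced by $P\to P_W\to\St$ gives a $W$-invariant
map $\HH_0(P)\to\cT$, again denoted by $\kappa$.

\subsection{Automorphic periods}\label{s2.4}
Let $\lambda:F_v^\times\to B$ be a locally constant homomorphism to a
$\Z_\ell$-module. Then
\[ \eta_\lambda(g)=\lambda(g\sigma/\sigma)\in C(\PP^1(F_v),B),\qquad
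\text{where }(g\sigma)(x)=g\,\sigma(g^{-1}x), \]
is a cocycle on $G(F_v)$. Let $c(\lambda)\in H^1(G(F_v),\St_v\otimes B)$ be the
class of $\frac12\eta_\lambda$. For $x\in F_v\smallsetminus\OO_v$ we have
$\sigma(x)=((x,1),x^2)$, so for $t\in F_v^\times$ we find
$\eta_\lambda(t)=2(1-t)(\lambda\one_{\OO_v})-\lambda(t)$. Hence the restriction of
$c(\lambda)$ to $F_v^\times$ is represented by
\begin{equation}\label{coc}
t\mapsto(1-t)(\lambda\one_{\OO_v})\in C_c(F_v,B).
\end{equation}
This function on $F_v^\times$ is constant near $0$, and we extend it by continuity.

For $y\in\HH_r(\Z_\ell)$ and $\lambda_i:F_{v_i}^\times\to B_i$ we define
\[
\Per_y(\lambda_1,\dots,\lambda_r)=
\kappa\big((c(\lambda_1)\cup\dots\cup c(\lambda_r))\cap y\big)
\in\cT\otimes B_1\otimes\dots\otimes B_r .
\]
If $\lambda_i$ factors through $W_{v_i}$, we also regard it as a class in
$H^1(W,B_i)$ which is trivial on the other factors of $W$.

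\begin{proposition}\label{P1}
For each $y\in\HH_r(\Z_\ell)$ there is $z\in H_r(W,\HH_0(P))$ such that
\[
(\lambda_1\cup\dots\cup\lambda_r)\cap\kappa(z)=\Per_y(\lambda_1,\dots,\lambda_r)
\]
whenever each $\lambda_i$ factors through $W_{v_i}$.
\end{proposition}

\begin{proof}
The standard complex computing $\HH_*(P)$ consists of flat $\Z_\ell[W]$-modules,
so its $W$-hyperhomology is $\HH_*(P_W)$. By Lemma~\ref{L1}(ii) there are edge maps
\[ \HH_j(P_W)\to H_j(W,\HH_0(P)), \]
and they commute with cap products by classes of $W$. Let $y'\in\HH_r(P_W)$ be
the image of $y$ under the inclusion of the constant functions, and let $z'$ be
the image of $y'$ under the edge map.

A homomorphism $\lambda:W_v\to B$ defines an extension $B\oplus\Z_\ell$ of
$\Z_\ell$ by $B$, with $w(b,a)=(b+a\lambda(w),a)$. Up to sign, cap product with
$\lambda$ is the corresponding connecting map. Tensoring with $P_v$ and taking
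$W_v$-coinvariants gives an exact sequence of $G(F_v)$-modules
\[
0\to C(\PP^1(F_v),B)\to\big(P_v\otimes(B\oplus\Z_\ell)\big)_{W_v}\to
C(\PP^1(F_v))\to0 .
\]
The constant function $1$ lifts to $\one_{\sigma(\PP^1)}\otimes(0,1)$, and $g-1$
sends this lift to $-\eta_\lambda(g)$. Applying this at each $v\in S$, we obtain
\[
(\lambda_1\cup\dots\cup\lambda_r)\cap y'=
\pm(\eta_{\lambda_1}\cup\dots\cup\eta_{\lambda_r})\cap y,
\]
with a sign that does not depend on the $\lambda_i$. We apply $\kappa$ and take
$z=\pm2^{-r}z'$.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S3}

We show that $\theta_\fm$ and $\theta_{\fm'}$ are periods of one class $y$. The
method is that of Spie\ss~\cite{Sp} and Dasgupta--Spie\ss~\cite{DS}; see
also~\cite{BG1,BG2}.

For $\Sigma\subset S$, let $\cF^\Sigma$ be the quotient of $\cF$ by the primes in
$\Sigma$. By Shapiro's lemma and the unit theorem,
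$H_i(F_+^\times,\Z[\cF^\Sigma])=0$ for $i>d-1+|\Sigma|$. For
$v\in S\smallsetminus\Sigma$ consider the exact sequence
\begin{equation}\label{ex}
0\to\Z[\cF^\Sigma]\xrightarrow{\ \varpi_v-1\ }\Z[\cF^\Sigma]\to
\Z[\cF^{\Sigma\cup\{v\}}]\to0 .
\end{equation}
Its connecting map identifies the top homology of the last term with the
$\varpi_v$-invariants in the top homology of the first. Since $\vartheta$ is
$\cF$-invariant, it is the image of a unique class
$\vartheta^S\in H_{d-1+r}(F_+^\times,\Z[\cF^S])$ under $r$ such maps. We define
$Z^S(\,\cdot\,)$ from $\vartheta^S$ in the way that $Z$ was defined from $\vartheta$.

If $M_v$ is an $F_v^\times$-module and $\varphi_v\in M_v$ is fixed by
$\OO_v^\times$, let $\gamma(\varphi_v)\in H^1(F_v^\times,M_v)$ be the class of the
cocycle which vanishes on $\OO_v^\times$ and sends $\varpi_v$ to $\varphi_v$. Up to
sign, the connecting map of~\eqref{ex} is cap product with $\gamma(1)$, for
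$M_v=\Z[\varpi_v^\Z]$. After changing the sign of $\vartheta^S$ if necessary,
functoriality gives
\begin{equation}\label{Z}
Z(\varphi_{v_1}\otimes\dots\otimes\varphi_{v_r}\otimes\varphi^S)=
\big(\gamma(\varphi_{v_1})\cup\dots\cup\gamma(\varphi_{v_r})\big)\cap Z^S(\varphi^S).
\end{equation}

We apply this to the vector $\phi$ of \S\ref{s2.1}, which is defined by the same
formula at level $K_0(p_0\fn)$. By Lemma~\ref{L2}, for $v\in S$ we may replace
$\phi_v$ by its image in $\St_v\otimes R=C_c(F_v,R)$. This image is the function
$[\,\cdot\,]\one_{\OO_v^\times}$, and the action is
$(t\varphi)(x)=[t]\varphi(x/t)$. The class $\gamma(\phi_v)$ is represented by
$t\mapsto(1-t)([\,\cdot\,]\one_{\OO_v})$. Subtracting the coboundary
$(1-t)\one_{\OO_v}$, we see that it is also represented by
\begin{equation}\label{coc2}
t\mapsto(1-t)\big(([\,\cdot\,]-1)\one_{\OO_v}\big)\in C_c(F_v,I_v).
\end{equation}
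By~\eqref{Z}, this proves that $\theta_\fm\in\cT\otimes I_S$.

The ring $R/I$ is the group ring of a quotient of $\Cl_\fm$, so it is free
over~$\Z_\ell$. The image of $F_+^\times$ in $(\A^S)^\times$ acts trivially on it.
Therefore $Z^S(\phi^S)$ gives, by~\eqref{cor}, a class
$y\in\HH_r(\Z_\ell)\otimes R/I$. We extend $\Per_y$ to such classes by linearity.
Let
\[ \lambda_i:F_{v_i}^\times\to I_{v_i}/I_{v_i}^2,\qquad t\mapsto[t]-1 . \]
Modulo $I_{v_i}^2$, the cocycle~\eqref{coc2} is the cocycle~\eqref{coc} for
$\lambda_i$. By~\eqref{Z} and the projection formula, the class of $\theta_\fm$
modulo $II_S$ is the image of $\Per_y(\lambda_1,\dots,\lambda_r)$ under
\begin{equation}\label{mult}
R/I\otimes\bigotimes_i I_{v_i}/I_{v_i}^2\to I_S/II_S .
\end{equation}

For $\lambda=\ord_v$, the cocycle~\eqref{coc} vanishes on $\OO_v^\times$ and sends
$\varpi_v$ to $\varpi_v\one_{\OO_v}$. Its class is therefore $\gamma(\one_{\OO_v})$.
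Now $\one_{\OO_v}$ is the image in $\St_v$ of the local vector used for the
modulus $\fm'$, so~\eqref{Z} also gives
\[ \theta_{\fm'}=\Per_y(\ord_{v_1},\dots,\ord_{v_r})\quad\text{in }\cT\otimes R/I . \]
Theorems~\ref{T1} and~\ref{T2} follow by applying~\eqref{mult} to the identity of
Theorem~\ref{T3}. \qed

\section{Comparison of automorphic periods with Tate periods}\label{S4}

It remains to prove Theorem~\ref{T3}. We write $\Gal_F$ and $\Gal_v$ for the
absolute Galois groups of $F$ and $F_v$, and $\chi$ for the $\ell$-adic cyclotomic
character. In local class field theory, uniformizers correspond to geometric
Frobenius elements. Let $\psi:\Gal_v\to\widehat W_v$ be the resulting surjection
onto the profinite completion of~$W_v$. An action of $W_v$ on a finitely
generated $\Z_\ell$-module extends to $\widehat W_v$.

\subsection{Vanishing of a Pontryagin product}\label{s4.1}
Since $W$ is abelian, its multiplication induces the Pontryagin product on its
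homology~\cite[Ch.~V, \S5]{Br}. We regard the Tate period $q_v$ as an element of
$W=H_1(W,\Z)$.

\begin{proposition}\label{P4}
Let $v\in S$ and $A=\Z/\ell^k\Z$. Let $\bL$ be a finite $A$-module with commuting
actions of $\Gal_F$ and $W$, the first being continuous. Let
$\pi:\bL\to E[\ell^k]$ be a $\Gal_F$-equivariant and $W$-invariant homomorphism.
Assume that:

\emph{\phantom{ii}(i)} a complex conjugation acts as $-1$ on $H_{r+1}(W,\bL)$;

\emph{\phantom{i}(ii)} for all $g,g'\in\Gal_v$ we have on $\bL$
\begin{equation}\label{rel}
\big(g-\chi(g)\psi(g)\big)\big(g'-\psi(g')^{-1}\big)=0;
\end{equation}

\emph{(iii)} the Tate subgroup $\mu_\ell\subset E[\ell]$ at $v$ is not stable under
$\Gal_F$.

\noindent Then $q_v\cdot\pi(z)=0$ in $H_{r+1}(W,E[\ell^k])$, for every
$z\in H_r(W,\bL)$.
\end{proposition}

\begin{proof}
Put $T=E[\ell^k]$. The Tate uniformization gives a basis $e^+,e^-$ of $T$, with
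$e^+$ a generator of $\mu_{\ell^k}$, such that for $g\in\Gal_v$
\[ ge^+=\chi(g)e^+,\qquad ge^-=e^-+\tau(g)e^+ , \]
where $\tau$ is a Kummer cocycle of $q_v$. In particular~\eqref{rel} holds on $T$,
with $W$ acting trivially. Let $\epsilon\in\End T$ send $e^-$ to $e^+$ and $e^+$ to $0$.

Let $\BB$ be the finite $A[W]$-module of pairs
$(\beta,\beta')\in\End_W(\bL)\times\End(T)$ with $\pi\beta=\beta'\pi$. For
$g\in\Gal_v$ put
\[ b(g)=\big(\psi(g)g-1,\ g-1\big)\in\BB . \]
By~\eqref{rel} we have $g\circ b(g')=\chi(g)\psi(g)b(g')$, and therefore
\[ b(gg')=b(g)+\chi(g)\psi(g)^2\,b(g') . \]
So $b$ defines a class in $H^1(\Gal_v,\BB(1))$, where $\Gal_v$ acts on $\BB$
through $\psi^2$. The second component of $b$ is $\tau\epsilon$ plus a coboundary.
Its class in $H^1(\Gal_v,\End(T)(1))=\End(T)\otimes F_v^\times$ is thus
$\epsilon\otimes q_v$.

Let $M$ be any finite $A[W]$-module, with $\Gal_v$ acting through $\psi^2$, and
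let $M^\vee$ be its Pontryagin dual. Pullback along $\psi^2$ gives a map
\[ H^1(W,M^\vee)=H^1(\widehat W,M^\vee)\to H^1(\Gal_v,M^\vee). \]
By local Tate duality, its dual is a map
\[ \partial:H^1(\Gal_v,M(1))\to H_1(W,M), \]
which is functorial in $M$. If $W$ acts trivially on $M$, the description of the
local pairing by the reciprocity map shows that
$\partial(x\otimes t)=\pm2x\otimes t$ for $x\in M$ and $t\in F_v^\times$. Hence
$\partial b\in H_1(W,\BB)$ maps to $\pm2\epsilon\otimes q_v$ in $H_1(W,\End T)$.

The evaluation map $\BB\otimes\bL\to\bL$ is equivariant for the multiplication
$W\times W\to W$. It defines a product
$\partial b\cdot z\in H_{r+1}(W,\bL)$, and by functoriality
\begin{equation}\label{prod}
\pi(\partial b\cdot z)=\pm2\,\epsilon\big(q_v\cdot\pi(z)\big)\quad
\text{in } H_{r+1}(W,T)=T\otimes H,
\end{equation}
where $H=H_{r+1}(W,A)$.

Write $q_v\cdot\pi(z)=e^+\otimes x^++e^-\otimes x^-$. As $\ell$ is odd,
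\eqref{prod} shows that $e^+\otimes x^-$ lies in the $\Gal_F$-submodule
$Q=\pi(H_{r+1}(W,\bL))$. Suppose that $x^-\ne0$, and let $x$ be a multiple of
$x^-$ of order $\ell$. Then $T\otimes x\simeq E[\ell]$, and $Q\cap(T\otimes x)$
corresponds to a submodule of $E[\ell]$ containing $\mu_\ell$. It is not all of
$E[\ell]$, because by (i) a complex conjugation acts on it as $-1$. So it
equals $\mu_\ell$, which contradicts (iii). Thus $x^-=0$ for every $z$.

The elements $q_v\cdot\pi(z)$ therefore form a $\Gal_F$-submodule of $T\otimes H$
contained in $e^+\otimes H$. If it were nonzero, it would meet some $T\otimes x$
with $x$ of order $\ell$ exactly in $\mu_\ell$. This again contradicts (iii).
\end{proof}

\subsection{The Galois module attached to the principal series}\label{s4.2}
Let $L'=\HH_0(\Z_\ell[G_S/J])$, and let $L$ be the largest direct summand of
$L'$ on which all the $U_v$, $v\in S$, act invertibly. It is a free
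$\Z_\ell$-module of finite rank with an action of $W$. Homology commutes with
direct limits, so Lemma~\ref{L3} gives
\begin{equation}\label{ord}
\HH_0(P)/\ell^k=L/\ell^k\qquad\text{for all }k\ge1 .
\end{equation}
We now define a module $\widetilde L$ with commuting actions of $\Gal_F$ and $W$,
and a map $\pi:\widetilde L\to T_\ell E$ which is $\Gal_F$-equivariant and
$W$-invariant.

In case (A), $L'$ is the first homology of a compactified modular curve relative
to its cusps. The curve and its Hecke correspondences are defined over $\Q$, so
$\Gal_\Q$ acts on~$L$. We take $\widetilde L=L$ and $\pi=\kappa$, with
$\Lambda_\ell=T_\ell E$. Up to a rational factor, $\kappa$ is the Manin--Drinfeld
projection followed by the map induced by a modular parametrization, so it is
equivariant.

In case (B), let $\TT\subset\End(L')$ be the $\Z_\ell$-algebra generated by the
$T_w$. The representation $E[\ell]$ is absolutely irreducible, so $L'\otimes\Q$
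is cuspidal. By~\cite{Ca1,Ta,Ca2} there is a representation of $\Gal_F$ on $\TT^2$
with determinant $\chi$, in which an arithmetic Frobenius at $w$ has trace $T_w$.
Its specialization at the eigenvalues of $E$ is $T_\ell E$. We take
$\widetilde L=L\otimes_\TT\TT^2$, and we let $\pi$ be the tensor product of
$\kappa$ with this specialization.

\begin{lemma}\label{L4}
The module $\bL=\widetilde L/\ell^k$ satisfies condition \emph{(i)} of
Proposition~\ref{P4}.
\end{lemma}

\begin{proof}
The module $A[G_S/J]$ is free over $A[\Delta]$, with coinvariants $A[G_S/J^0]$. So
there is a spectral sequence
\[ H_i\big(\Delta,\HH_j(A[G_S/J])\big)\Rightarrow\HH_{i+j}(A[G_S/J^0]). \]
In case (B), Lemma~\ref{L1} then gives $H_i(\Delta,L'/\ell^k)=0$ for $i>0$, and the
same follows for $\bL\simeq(L/\ell^k)^2$. Hence
$H_{r+1}(W,\bL)=H_{r+1}(\Z^r,\bL_\Delta)=0$.

In case (A), the curves of levels $JK^S$ and $J^0K^S$ are connected, since $\Delta$ has
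odd order. At both levels the only nonzero $\HH_j$ with $j\ne0$ is
$\HH_1\simeq A$. It is generated by the fundamental class, on which complex
conjugation acts as $-1$. Complex conjugation acts on the spectral sequence
through $G(\Q)/G(\Q)^+$. The previous argument applies to the $+1$-eigenspaces, and
shows that $H_{r+1}(W,\bL)^+=0$.
\end{proof}

For the next lemma we recall local-global compatibility. Let $\Pi$ be a cuspidal
representation of $G$ of parallel weight two, and let $\rho_\Pi$ be its $\ell$-adic
representation, with determinant $\chi$. At every prime $v$, the Frobenius
semisimplified Weil--Deligne representation of $\rho_\Pi$ is the Langlands
parameter of $\Pi_v$ twisted by $|\cdot|^{1/2}$. For $v\mid\ell$, the
representation $\rho_\Pi|_{\Gal_v}$ is potentially semistable, with the same
Hodge--Tate weights as $1\oplus\chi$. See~\cite{Ca1,Ta} and~\cite[Thm.~1]{Sk}.

\begin{lemma}\label{L5}
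For each $v\in S$, the relation~\eqref{rel} holds on $\widetilde L$.
\end{lemma}

\begin{proof}
Since $\widetilde L$ is torsion-free, we may extend scalars to $\overline\Q_\ell$.
As a module over $\Gal_v\times W_v$, the cuspidal part is then a sum of modules
$\rho_\Pi\otimes M$. By Lemma~\ref{L3}, $M$ is dual to the part of
$\Hom_{G(F_v)}(P_v,\Pi_v)$ on which the eigenvalues of $\varpi_v$ are $\ell$-adic
units. This space of homomorphisms is the part of $\Pi_v^{J_v}$ on which $U_v$ is
invertible. It embeds in the Jacquet module of $\Pi_v$, so it has dimension at
most two.

Let $\psi_0$ be a character of $W_v$ occurring in $M$. Then $\Pi_v$ is a quotient
of $P_v\otimes_{W_v}\psi_0$, which is the unnormalized induction
$\Ind(\psi_0^{-1})$ from the upper triangular subgroup. So the Weil group acts in
the parameter of $\rho_\Pi$ with the characters $\psi_0|\cdot|$ and $\psi_0^{-1}$.
The only other character that can occur in $M$ is $\psi_0^{-1}|\cdot|^{-1}$, and
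$M$ is semisimple unless this equals $\psi_0$. When $M$ is semisimple, it suffices
to show that $\rho_\Pi|_{\Gal_v}$ has a subrepresentation $\chi\psi_0$ with
quotient $\psi_0^{-1}$.

$\bullet$ Suppose that $v\mid\ell$. Since $\psi_0(\varpi_v)$ is a unit, $M$ is a
line, and the Newton and Hodge polygons of $\rho_\Pi|_{\Gal_v}$ coincide. The part of
its filtered module with the smaller slope is then weakly admissible, and it
gives the required subrepresentation.

$\bullet$ Suppose that $v\nmid\ell$ and $\Pi_v$ is special. It is a quotient of
$\Ind(\psi_0^{-1})$ only if $\psi_0^2=1$ and $\Pi_v\simeq\St_v\otimes\psi_0$. Then
$\rho_\Pi|_{\Gal_v}$ is an extension of $\psi_0$ by $\chi\psi_0$.

$\bullet$ Suppose that $v\nmid\ell$ and $\Pi_v$ is an irreducible principal
series. If $\chi\psi_0\ne\psi_0^{-1}$, then $\rho_\Pi|_{\Gal_v}$ is the direct sum
of these characters. If they are equal, let $o:\Gal_v\to\Z_\ell$ be a surjective
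unramified homomorphism. Then $g$ acts on $\rho_\Pi$ as
$\psi_0(g)^{-1}(1+o(g)\alpha)$, and $\psi(g)$ acts on $M$ as
$\psi_0(g)(1+o(g)\beta)$, with $\alpha^2=\beta^2=0$. The operators $\alpha$ and
$\beta$ commute on $\rho_\Pi\otimes M$, and the left side of~\eqref{rel} is a
multiple of $(\alpha-\beta)(\alpha+\beta)=0$.

This settles case (B). In case (A), the Manin--Drinfeld theorem gives a
complement to the cuspidal part, which embeds in the space of divisors on the
cusps. The functions on the cusps, at all levels, form the sum of the unnormalized
inductions $\Ind(\nu)$, over the finite order characters $\nu$ of
$\A^\times/\Q_+^\times$. On the part of the divisors dual to $\Ind(\nu)$, the
operator $T_w$ acts as $w\nu(\varpi_w)+\nu(\varpi_w)^{-1}$. Since $\Gal_\Q$ acts on
the cusps through a finite group, the Eichler--Shimura relation shows that it acts
on this part by $\nu$. The group $W_v$ acts semisimply on it, and its characters
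$\psi_0$ satisfy $\nu_v=\psi_0^{-1}$ or $\nu_v=\psi_0|\cdot|$. In the first case
the second factor of~\eqref{rel} is zero. The second case forces $v\nmid\ell$,
because $\psi_0(\varpi_v)$ is a unit, and then the first factor is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
The group $\lambda_i(\OO_{v_i}^\times)$ is a finite $\ell$-group. We may therefore
choose the subgroups $V$ in \S\ref{s2.3} so that each $\lambda_i$ factors through
$W_{v_i}$. Let $z$ be the class of Proposition~\ref{P1}, and fix $k\ge1$.
By~\eqref{ord}, $z$ gives a class in $H_r(W,L/\ell^k)$.

By Lemmas~\ref{L4} and~\ref{L5}, Proposition~\ref{P4} applies to
$\bL=\widetilde L/\ell^k$ at each $v\in S$. Indeed, its condition (iii) is~\eqref{H} in
case (A), and follows from irreducibility in case (B). We apply it to $z$ in
case~(A), and to $z\otimes e$ in case (B), with $e$ a basis vector of~$\TT^2$. In
both cases we obtain
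\[ q_v\cdot\kappa(z)=0\quad\text{in }H_{r+1}(W,\cT/\ell^k). \]

Cap product with a homomorphism on $W$ is a graded derivation for the Pontryagin
product. Take $v=v_i$, and cap the last equation with the $\lambda_j$ for $j\ne i$,
which vanish on $q_v$. Then cap it with $\ord_v$ and with $\lambda_i$. By
Proposition~\ref{P1}, the result is
\[
\ord_v(q_v)\,\Per_y(\lambda_1,\dots,\lambda_i,\dots,\lambda_r)\equiv
\Per_y(\lambda_1,\dots,\ord_v,\dots,\lambda_r)\otimes\lambda_i(q_v)
\pmod{\ell^k},
\]
with $\lambda_i(q_v)$ placed in the $i$-th factor. Both sides lie in a finitely
generated $\Z_\ell$-module and $k$ is arbitrary, so they are equal. The same identity
holds when some of the $\lambda_j$ are replaced by $\ord_{v_j}$. Using it for
$i=1,\dots,r$ in turn proves the theorem. \qed

\section{Numerical examples}\label{S5}

In both examples $m=p$ is prime, so Theorem~\ref{T1} takes the form~\eqref{e0}. We
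find $\tilde q$ modulo $p$ from the congruence $q\,j(E)\equiv1\pmod p$.

\begin{example}\label{ex1}
Let $E$ be the curve $y^2+xy=x^3+x^2-4x-5$ of conductor $39$, and take $p=13$ and
$\ell=3$. Since $a_2=1$ and $X^2-X+2$ is irreducible modulo $3$, the module $E[3]$
is irreducible, and we may take $D=1$. We have $j(E)=217^3/(3^2\cdot13^2)$, so
$\ord(q)=2$ and $\tilde q\equiv9\pmod{13}$.

Let $\omega\approx1.6534$ be the least positive real period. Summing the
$q$-expansion of $f$ numerically gives $\ms0=\omega/2$ and
\[
\operatorname{Re}\,\ms{a/13}=\begin{cases}\omega&\text{if }a\equiv\pm1,\\
-\omega&\text{if }a\equiv\pm4,\\ 0&\text{otherwise.}\end{cases}
\]
After doubling both sides, the theorem says that $4^{-8}$ a $\tilde q$ agree
modulo cubes in $\FF_{13}^\times$. Indeed $4^{-8}\equiv9\pmod{13}$, and $9$ is
not a cube.
\end{example}

\begin{example}\label{ex2}
Take $p=11$ and the Eisenstein prime $\ell=5$. The curve $X_0(11)$ has
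$j=-2^{12}31^3/11^5$, and $\ord(q)=5$ is maximal in the isogeny class,
so~\eqref{H} holds. We take $D=5$, and then $D\ms0$ is a primitive vector of the
N\'eron lattice. The left side of~\eqref{e0} is a multiple of $5$, so the theorem
says that $\tilde q$ is a fifth power modulo $11$. Indeed $\tilde q\equiv-1$.

The isogenous curve $X_1(11)$ has $j=-2^{12}/11$, and it does not satisfy~\eqref{H}.
Its N\'eron lattice $\Lambda$ has index $5$ in that of $X_0(11)$, and the latter
contains all the $\ms{a/11}$. For $D=25$ we have $D\ms x\in\Lambda$ for all $x$,
the vector $D\ms0$ is primitive in $\Lambda$, and $D\ms{a/11}\in5\Lambda$. The
congruence would again force $\tilde q$ to be a fifth power, but
$\tilde q\equiv8\pmod{11}$. So Theorem~\ref{T1} is false without
condition~\eqref{H}.
\end{example}

\end{document}
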